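# Finite-time blow-up for the hard-sphere Boltzmann equation in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge4$ we construct smooth positive local Maxwellians on the torus whose evolution under the hard-sphere Boltzmann equation develops infinite density in finite time. The same holds in three space dimensions when the velocity has at least six components, which is a model of a polyatomic gas. The solutions follow smooth self-similar implosions of the Euler equations. We construct these implosions by a complex-analytic argument that needs no numerical input.

## 1. Introduction

Let $3\le n\le d$. We consider

$$DF=Q(F,F),\qquad D=\partial_t+\sum_{i=1}^n v_i\partial_{x_i},\qquad x\in\mathbb T^n,\ v\in\mathbb R^d,\tag{1.1}$$

$$Q(f,g)=\int_{\mathbb R^d}\int_{S^{d-1}}|(v-v_*)\cdot\omega|\,\big(f(v_*')g(v')-f(v_*)g(v)\big)\,d\omega\,dv_*,$$

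where $v-v'=v_*'-v_*=((v-v_*)\cdot\omega)\omega$. For $n=d$ this is Boltzmann's equation for hard spheres in dimension $d$. We take the period to be $10$; the scaling $F\mapsto\lambda F(\lambda t,\lambda x,v)$ gives any other period.

### Previous results

Much of the large-data theory is conditional. The Gaussian lower bounds of Mouhot [M1] and Imbert–Mouhot–Silvestre [IMS], the regularity theorem of Imbert–Silvestre [IS], and the convergence theorem of Desvillettes–Villani [DV] all assume at least that the mass and energy densities stay bounded. In [IMS], which works in arbitrary dimension, proving such bounds in general is called an outstandingly difficult problem.

Singularities are known only for kernels that grow faster than the hard-sphere kernel. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang [B+] constructed them for the Landau equation. Jiang, Shao, Wei, Zhang and Zhou [J+] constructed them for the cutoff Boltzmann equation with kernel $|v-v_*|^\gamma$. Both work in $\mathbb R^3$ with $\sqrt3<\gamma\le2$, whereas hard spheres have $\gamma=1$ and inverse-power forces have $\gamma<1$. Golding, Henderson and Silvestre [GHS] showed that the known three-dimensional implosions cannot be used in this way when $\gamma<\sqrt3$. To my knowledge, no blow-up from smooth, rapidly decaying data was known for hard spheres in any dimension.

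### Results

Let $\mathcal S$ be the space of smooth functions on $\mathbb T^n\times\mathbb R^d$ whose derivatives all decay faster than any power of $|v|$. Put
$$\alpha_+=\frac{n-1}{(1+\sqrt d)^2}.$$

**Theorem 1.** *Suppose that $4\le n\le d$, or that $n=3$ and $d\ge6$. For infinitely many $\alpha\in(1/d,\alpha_+)$ there are $T>0$ and a strictly positive local Maxwellian $F_0\in\mathcal S$ with the following property. Equation (1.1) has a unique solution $F\in C([0,T);\mathcal S)$ with datum $F_0$. It is nonnegative, and as $t\uparrow T$,*
$$\int F(t,0,v)\,dv\sim C_1(T-t)^{-\frac{d\alpha}{1+\alpha}},\qquad \int |v|^2F(t,0,v)\,dv\sim C_2(T-t)^{-\frac{(d+2)\alpha}{1+\alpha}}$$
*with $C_1,C_2>0$. Both densities stay bounded away from $x=0$.*

Thus global regularity and the hydrodynamic bounds both fail for hard spheres in every dimension $d\ge4$, for data with finite mass, energy and entropy.

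For $n=3$ our solutions depend on $v$ only through $(v_1,v_2,v_3)$ and the internal energy $\frac12\sum_{i>3}v_i^2$. They therefore solve a Boltzmann equation on $\mathbb T^3$ for molecules with $d-3$ internal degrees of freedom, with the collision law induced by (1.1). The case $d=6$ has the adiabatic exponent $4/3$ of rigid nonlinear molecules.

The dimensional hypothesis is exactly $d\alpha_+>1$. It fails for $n=d=3$, and **that case remains open**. Non-cutoff kernels are not treated here either.

The proof needs self-similar solutions of the isentropic Euler equations in $\mathbb R^n$ with adiabatic exponent $1+2/d$. Their radial velocity $U(R)$ and sound speed $\Sigma(R)$ solve
$$\alpha\Sigma+Z\Sigma'+\frac\Sigma d\Big(U'+\frac{n-1}RU\Big)=0,\qquad \alpha U+ZU'+d\,\Sigma\Sigma'=0,\qquad Z:=R+U.\tag{1.2}$$
Throughout, $r=1+\alpha$.

**Theorem 2.** *Let $3\le n\le d$. For a sequence of values $\alpha\uparrow\alpha_+$, system (1.2) has a solution on $[0,\infty)$ such that:*

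1. *$U(|y|)y/|y|$ and $\Sigma(|y|)>0$ are smooth on $\mathbb R^n$;*
2. *$R^\alpha U$ and $R^\alpha\Sigma$ are analytic functions of $R^{-r}$ near $R=\infty$, and $\lim R^\alpha\Sigma>0$;*
3. *for some $R_s>0$ we have $Z>\Sigma$ on $(R_s,\infty)$ and $\min(Z',Z/R)>|\Sigma'|$ on $[0,R_s]$.*

Smooth implosions were discovered by Merle, Raphaël, Rodnianski and Szeftel [MRRS]. Their theorem excludes the monatomic case $n=d$, and it assumes a non-vanishing condition that is checked numerically. For $n=3$, [BCG] gives a computer-assisted construction for every adiabatic exponent, with a sequence approaching the critical speed when $d=5$. The case $n=d=3$ is treated in [SWWZ]. These results do not supply the profiles needed here.

### Method and credit

The proof of Theorem 2 is the main new ingredient. We compare two separatrices in complex time and show that their difference winds infinitely often as $\alpha\uparrow\alpha_+$. The Blaschke condition replaces the non-vanishing condition of [MRRS].

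The lifting of an implosion to a kinetic equation follows [B+, J+]. Two devices that we use appear in [J+]: a Gaussian weight with a polynomial tail depending on the local Knudsen number, and the joint estimate of the top derivatives of the fluid and kinetic parts. Our form of the weight encodes the splittings of [Ca, GMM]. The Euler stability argument draws on [MRRS, CGSS], and the weight in the supersonic region on [CCSV].

## 2. Proof of Theorem 2

Notation introduced in this section is local to it. We use the Briot–Bouquet theorem: if $H$ is holomorphic, $H(0,y_0)=0$, and the *exponent* $\partial_yH(0,y_0)$ is not a positive integer, then $xy'=H(x,y)$ has a unique holomorphic solution with $y(0)=y_0$. This solution is holomorphic in parameters.

### 2.1. The inner orbit

Let $0<\alpha\le\alpha_+$. Write $U=-wR$, $\Sigma^2=SR^2$, $p=1-w$ and $\zeta=w/p$. A dot denotes $R\,d/dR$. Set
$$A=\frac{nw-d\alpha}p=(n-d\alpha)\zeta-d\alpha,\qquad B=\frac{w(r-w)}{p^2}=\zeta(r+\alpha\zeta),$$
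$$N_0=p^2\Big(1+\frac{B-A}d\Big),\qquad N_1=\frac{p^2B}A.$$
Then (1.2) becomes
$$(S-p^2)\dot w=p(p^2B-SA),\qquad (S-p^2)\dot S=2S(N_0-S).\tag{2.1}$$

The polynomial $B-A=\alpha\zeta^2-(n-1-(d+1)\alpha)\zeta+d\alpha$ has roots $0<\zeta_-\le\sqrt d\le\zeta_+$, which coincide exactly when $\alpha=\alpha_+$. If $w_\pm$ are the corresponding values of $w$, then
$$p^2(B-A)=(n-1)(w-w_-)(w-w_+),\qquad N_1-N_0=\frac{p^2(B-A)(d-A)}{dA}.\tag{2.2}$$
In particular $N_0'<0$ for $w\le w_-$.

Define $w_c$ and $w_*$ by $A(w_c)=0$ and $A(w_*)=d$. We have
$$0<A(\zeta_-)=B(\zeta_-)\le B(\sqrt d)\le\sqrt d\,\frac{\sqrt d+n}{\sqrt d+1}\le d.\tag{2.3}$$
So $w_c<w_-\le w_*$, with equality only if $n=d$ and $\alpha=\alpha_+$.

In the variable $m=1/S$, orbits solve
$$2m(1-mN_0)\,w_m=mp^3B-(nw-d\alpha).\tag{2.4}$$
The exponent at $(0,w_c)$ is $-n/2$. Hence there is a holomorphic solution
$$w=w_c+m\,\frac{(p^3B)(w_c)}{n+2}+O(m^2),$$
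which we call the *inner orbit*. Along it $\dot m=m(2+O(m))$, so $m$ is an analytic function of $R^2$ with a simple zero at $0$. This gives property 1 near the origin.

Write $S=(1-\Xi)N_0+\Xi N_1$. Then $S_w=-2S\Xi/(pA(1-\Xi))$, and
$$(N_1-N_0)\,\Xi_w=\Phi:=-(1-\Xi)N_0'-\Xi N_1'-\frac{2S\,\Xi}{pA(1-\Xi)},\tag{2.5}$$
$$S-p^2=p^2(B-A)\frac{(1-\Xi)A+\Xi d}{dA},\qquad \dot w=\frac{pA(1-\Xi)(d-A)}{(1-\Xi)A+\Xi d}.\tag{2.6}$$

On the inner orbit, $\Xi=\Xi_{\rm in}\to n/(n+2)$ as $w\downarrow w_c$. For $w_c<w\le w_-$ we have $\Phi>0$ at $\Xi=0$ and $\Phi\to-\infty$ as $\Xi\uparrow1$. Hence $\Xi_{\rm in}$ exists on $(w_c,w_-)$ with values in $(0,1)$. There $S>p^2$ and $\dot w>0$.

The function $\Phi(w_-,\cdot)$ is concave. It therefore has a single zero $\Xi_0\in(0,1)$, at which $\partial_\Xi\Phi<0$. Since $\int^{w_-}dw/(N_1-N_0)=\infty$, we get $\Xi_{\rm in}\to\Xi_0$ as $w\uparrow w_-$. This includes the case $\alpha=\alpha_+$.

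Call $\alpha\in(0,\alpha_+)$ *regular* if $\Xi_{\rm in}$ extends holomorphically across $w_-$. In that case (2.6) shows that the profile continues analytically through a finite radius $R_s$, where $S-p^2$ has a simple zero.

**Lemma 2.1.** *The set of regular values contains no interval.*

*Proof.* We first show that if it contains an interval, then every $\alpha\in(0,\alpha_+)$ is regular.

Fix $\alpha_0\in(0,\alpha_+)$. Since $\Xi_0$ is attracting, for small $\rho$ and $\alpha$ near $\alpha_0$ the function $\Xi_{\rm in}$ is uniformly close to $\Xi_0$ on $0<w_--w\le\rho$. In the variable $\log(w_--w)$, equation (2.5) is a nonsingular holomorphic equation with right side $O(|\Xi-\Xi_0|+|w-w_-|)$. Thus $\Xi_{\rm in}$ continues once around each circle $|w-w_-|=\rho'\le\rho$ and stays bounded. So $\alpha$ is regular if and only if continuation around the circle of radius $\rho$ returns the initial value. The discrepancy is real-analytic in $\alpha$. Hence the interior of the regular set is closed in $(0,\alpha_+)$, which proves the claim.

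Now suppose that every $\alpha$ is regular, and let $\alpha\downarrow0$. Then $w_-\to0$ and $S_-:=(1-w_-)^2\to1$. Since $S_w<0$, we may regard $w$ as a function of $S$, holomorphic at $S_-$. Put $\eta=(w-w_-)/(S-S_-)$, which is negative for $S>S_-$. By (2.1),
$$\eta+(S-S_-)\eta_S=w_S=H(S,\eta,\alpha).$$
Here $H$ is holomorphic near $\{|S-1|\le\frac34,\ \eta=\alpha=0\}$, and
$$H(S,0,0)=0,\qquad H(1,-b,0)=-\frac{(n-1)b}{2(1-|N_0'(0)|b)}<-b\quad\text{for small }b>0.$$
The last inequality uses $n\ge3$.

It follows that $\eta\to0$ uniformly on $(S_-,\infty)$. Otherwise fix a small $b$, and along a sequence $\alpha\to0$ take the largest $S$ at which $\eta=-b$. There $\eta_S\ge0$, so $H\ge-b$. But $S-S_-\le w_-/b\to0$, a contradiction.

Continuing $\eta$ around circles as before, we find that $w$ is holomorphic in $|S-S_-|<\frac12$ for small $\alpha$. On $|S-1|=\frac14$ it depends analytically on $\alpha$ and vanishes at $\alpha=0$. By Cauchy's formula, $\omega=\partial_\alpha w|_{\alpha=0}$ is holomorphic at $S=1$.

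On the other hand, (2.4) gives $2m(1-m)\omega_m=(m-n)\omega+d$. The Taylor coefficients at $m=0$ satisfy
$$\omega_0=d/n,\qquad (2j+n)\omega_j=(2j-1)\omega_{j-1}.$$
The radius of convergence is exactly $1$, and $m=1$ is the only possible singularity on the unit circle. This is a contradiction. ∎

### 2.2. Winding near $\alpha_+$

If $n<d$, put $w_\sharp=w_+$ and $j=1$. If $n=d$, put $w_\sharp=w_*=(w_-+w_+)/2$ and $j=2$. In both cases let
$$s=(w_\sharp-w)^j,\qquad\epsilon=(w_\sharp-w_-)^j.$$
The discriminant of $B-A$ has a simple zero at $\alpha_+$, so $\alpha$ and $w_\sharp$ are holomorphic functions of $\epsilon$ near $0$. By (2.2), equation (2.5) reads
$$s(s-\epsilon)\,\Xi_s=\Theta(w,\Xi,\epsilon),$$
where $\Theta$ is $-\Phi$ times a holomorphic function of $(w,\epsilon)$ that is positive for real arguments.

At $s=\epsilon=0$, $\Theta$ is a positive multiple of $\Xi/(A(1-\Xi))-1$. From now on $\Xi_0$ denotes the zero of this function, and $a>0$ is the value of $\partial_\Xi\Theta$ there.

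Introduce the complex time $z$ by
$$s=\frac{\epsilon}{1-e^{\epsilon z}}\qquad(s=-1/z\text{ if }\epsilon=0).$$
Then $d\Xi/dz=\Theta$. Choose a small disc $\mathbb D=\{|\Xi-\Xi_0|\le b\}$, and then $s_0>0$, such that
$$|\partial_\Xi\Theta-a|\le a/10,\qquad|\Theta(w,\Xi_0,\epsilon)|\le ab/10\qquad(\Xi\in\mathbb D,\ |s|,|\epsilon|\le s_0).$$
On $\partial\mathbb D$ we then have $\operatorname{Re}\big(e^{i\varphi}\overline{(\Xi-\Xi_0)}\,\Theta\big)>0$ for $|\varphi|\le\pi/4$. This gives a trapping property.

> **(T)** While $|s|\le s_0$, a solution starting in $\mathbb D$ stays in $\mathbb D$ when $z$ moves in a direction $-e^{i\varphi}$ with $|\varphi|\le\pi/4$.

Take $l$ large and then $\epsilon_0$ small, and let $z_1=(-2+i)l$. On every path below, $|z|\ge l/2$. Moreover $\epsilon z$ lies either in the strip $|\operatorname{Im}|\le\pi$ or within $3l\epsilon_0$ of the sector $|\arg|\le7\pi/16$. Thus $|1-e^{\epsilon z}|\gtrsim\min(1,|\epsilon z|)$, and so $|s|\lesssim\max(|\epsilon|,1/l)$, which is below $s_0$. When $j=2$ we take the principal root of $s$ at $z_1$ and continue it along the paths.

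**The inner solution.** For $\epsilon=0$, $\Xi_{\rm in}$ lies in the interior of $\mathbb D$ at $z=-l$. The same then holds for complex $|\epsilon|<\epsilon_0$. By (T) it continues to $z_1$, holomorphically in $\epsilon$.

For real $\epsilon>0$, continue it along $(-\infty,-l]$, and from there in the direction $e^{3\pi i/4}$ up to the line $\operatorname{Im}z=\pi/\epsilon$. This line corresponds to $0<s<\epsilon$. The region covered includes the upper half of a punctured neighbourhood of $s=\epsilon$. Let $z_2$ be the point of this line on the ray from $-l$ through $z_1$.

If $\Xi_{\rm in}(z_2)$ is real, then $\Xi_{\rm in}$ is real on both sides of $s=\epsilon$. Schwarz reflection and the removable singularity theorem give
$$\Xi_{\rm in}(z_2)\in\mathbb R\ \Longrightarrow\ \alpha\text{ is regular}.\tag{2.7}$$

**The outer solution.** Let $\operatorname{Re}\epsilon>0$. By Rouché's theorem, $\Theta(w_\sharp,\cdot,\epsilon)$ has a unique zero in the interior of $\mathbb D$. The exponent there, in the variable $w-w_\sharp$, is $-j\,\partial_\Xi\Theta/\epsilon$, which is not a positive real number. Let $\Xi_{\rm out}$ be the holomorphic solution through this point.

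At the far end of the ray $z_1+e^{-i(\arg\epsilon)/8}[0,\infty)$ we have $s\to0$. By (T), $\Xi_{\rm out}$ continues back along this ray to $z_1$. The path varies continuously with $\epsilon$, so
$$\Delta(\epsilon)=(\Xi_{\rm in}-\Xi_{\rm out})(z_1)$$
is holomorphic and bounded on the half-disc $\{|\epsilon|<\epsilon_0,\ \operatorname{Re}\epsilon>0\}$.

For real $\epsilon$, $\Xi_{\rm out}$ continues in the same way along every horizontal line with $l\le\operatorname{Im}z\le\pi/\epsilon$. It is real on the top line.

**Their difference.** For real $\epsilon>0$, the difference $\delta=\Xi_{\rm in}-\Xi_{\rm out}$ solves $\delta_z=\gamma\delta$ on $[z_1,z_2]$. Here $\gamma$ is an average of $\partial_\Xi\Theta$ over a segment in $\mathbb D$, so $|\gamma-a|\le a/10$. Hence
$$\delta(z_2)=\Delta(\epsilon)e^{\Gamma(\epsilon)},\qquad\Gamma=\int_{z_1}^{z_2}\gamma\,dz,\qquad\operatorname{Im}\Gamma\gtrsim1/\epsilon,\tag{2.8}$$
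and $\Gamma$ is continuous in $\epsilon$.

**Lemma 2.2.** *There are arbitrarily small $\epsilon>0$ for which $\delta(z_2)$ is real and positive.*

*Proof.* By (2.7) and Lemma 2.1, $\Delta\not\equiv0$. So one of the bounded holomorphic functions $\Delta(\epsilon)\pm\overline{\Delta(\bar\epsilon)}$ is not identically zero. By the Blaschke condition, its zeros $\epsilon_i\in(0,\epsilon_0/2)$ satisfy $\sum\epsilon_i<\infty$. Therefore only $o(1/\epsilon)$ of them exceed $\epsilon$.

On an interval free of these zeros, $\Delta$ stays in an open half-plane. If the lemma were false, then for small $\epsilon$ the number $\delta(z_2)$ would stay in $\mathbb C\setminus[0,\infty)$ on each such interval. Then $\operatorname{Im}\Gamma$ would vary by at most $3\pi$ on each of them. This gives $\operatorname{Im}\Gamma=o(1/\epsilon)$, contradicting (2.8). ∎

### 2.3. Continuation to infinity

Fix a small $\epsilon$ as in Lemma 2.2. Then $\alpha$ is regular, and the real continuation of the inner orbit past $w_-$ lies above $\Xi_{\rm out}$.

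As $\operatorname{Re}z$ increases along the top line, $\delta$ grows exponentially for as long as $\Xi_{\rm in}\in\mathbb D$. So $\Xi_{\rm in}$ reaches $\Xi_0+b$. For small $s_0$, $\Theta$ has a positive lower bound on $[\Xi_0+b,1)$. Hence $\Xi_{\rm in}\to1$ at some $w_1\in(w_-,w_\sharp)$.

On $(w_-,w_\sharp)$ we have $N_1<N_0<p^2$ by (2.2). Thus the orbit satisfies $S<p^2$ after $R_s$, and it reaches the nonsingular point $(w_1,N_1(w_1))$ of (2.1).

Both $N_0$ and $p^2$ are decreasing on $w\le w_1$. So in the region
$$\{w\le w_1,\ 0<S\le N_1(w_1)\}$$
the quantities $N_0-S$ and $p^2-S$ are bounded below and comparable. The region is forward invariant, because $\dot S<0$ in it and $\dot w\le0$ on its right edge. In it, $-\dot S\gtrsim S$ and
$$\dot w=-\frac{p(r-w)}{p^2-S}\,w+O(S),\qquad\frac{p(r-w)}{p^2-S}\ge1.$$
Hence the orbit is global and tends to $(0,0)$.

In the variables $(w,\sqrt S)$ the vector field is analytic at the origin, with linear part $-r\,\mathrm{Id}$. Poincaré's linearization theorem gives property 2. We have also proved property 1, and that $Z>\Sigma$ for $R>R_s$.

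### 2.4. The inequality on $[0,R_s]$

For $0<R<R_s$ put $M=Z/\Sigma\in(0,1)$, $G=\dot w/p>0$ and $\chi=(A+G)/d>0$. From (1.2) and (2.1),
$$Z'=p(1-G)<Z/R,\qquad\Sigma'=p\chi/M,\qquad(1-M^2)G=M^2B-A,$$
$$\dot M=M(1-G-\chi),\qquad\dot\zeta=(1+\zeta)G.$$
We must show that $M(1-G)>\chi$. Set
$$f(M)=\frac{M(dM+1)}{d+M},\qquad\varrho(\zeta)=\frac{1+A}{1+B}.$$
Substituting for $G$ gives
$$d(1-M^2)\big(M(1-G)-\chi\big)=M(d+M)(1+B)\,(\varrho-f).$$
So we need $f<\varrho$. This holds near $R=0$, where $M\to0$.

At a first point of equality we would have $G=(dM-A)/(dM+1)$, and
$$\frac{dM+1}M\,(f-\varrho)^{\displaystyle\cdot}=f'(M)(1-M)(1+A)-\varrho'(\zeta)(1+\zeta)\Big(d-\frac AM\Big).\tag{2.9}$$
We estimate the factors on the right.

- The function $f$ is convex, with $f(0)=0$ and $f(1)=1$. So $f'(M)(1-M)\le1-\varrho$ and $M\ge\varrho\ge A/B$.
- Since $1-\varrho=\alpha(\zeta_--\zeta)(\zeta_+-\zeta)/(1+B)$, we have $\varrho'\ge(1-\varrho)/(\zeta_--\zeta)$.
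- By (2.3), $d-A/M\ge B(\zeta_-)-B(\zeta)\ge(\zeta_--\zeta)(1+\alpha\zeta)$.

As $(1+\zeta)(1+\alpha\zeta)=1+B$, the right side of (2.9) is at most $(1-\varrho)(A-B)<0$. This is impossible at a first point of equality.

At $R=0$ we have $Z'=p>0=\Sigma'$. At $R_s$ the inequality $Z'>\Sigma'$ is strict because $S-p^2$ has a simple zero. Theorem 2 is proved. ∎

## 3. The collision operator

Write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\|g\|_p=\|\langle v\rangle^pg\|_{L^2}$. Split $Q(f,g)=Q^+(f,g)-\lambda[f]g$, where $\lambda[f]$ is a positive constant times $|\cdot|*f$. Clearly $\|\lambda[f]g\|_p\lesssim\|f\|_{d+2}\|g\|_{p+1}$.

**Lemma 3.1.** *There are constants $\eta_p$, tending to $0$ as $p\to\infty$, such that for $p\ge d$*
$$\|Q^+(f,g)\|_p\le\eta_p\big(\|f\|_{L^1}\|g\|_{p+1}+\|g\|_{L^1}\|f\|_{p+1}\big)+C_p\big(\|f\|_{d+2}\|g\|_p+\|g\|_{d+2}\|f\|_p\big).$$

*Proof.* Write $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$, and let $2\beta$ be the angle between $\sigma$ and $v-v_*$. Then
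$$\int Q^+(f,g)\langle v\rangle^pH\,dv=\int b(\beta)\,|v-v_*|\langle v'\rangle^pf(v_*)g(v)H(v')\,d\sigma\,dv\,dv_*,$$
where $b=C(\sin\beta)^{3-d}$ is integrable on the sphere. After exchanging $v$ and $v_*$ where $\beta>\pi/4$, it suffices to treat an integrable $b$ supported in $\beta\le\pi/4$.

We have $\langle v'\rangle\le\cos\beta\,\langle v\rangle+2\langle v_*\rangle$ and $\langle v'\rangle\le\sin\beta\,\langle v_*\rangle+2\langle v\rangle$. Use the first bound if $|v_*|\le|v|$ and the second otherwise. This gives
$$|v-v_*|\langle v'\rangle^p\le\cos^p\!\beta\,\langle v\rangle^{p+1}+\sin^p\!\beta\,\langle v_*\rangle^{p+1}+C_p\big(\langle v\rangle^p\langle v_*\rangle^2+\sin^{p-1}\!\beta\,\langle v_*\rangle^p\langle v\rangle^2\big).$$

Fix $\beta$ and average over the azimuth of $\sigma$. For fixed $v_*$, the map $v\mapsto v'$ sends Lebesgue measure to $\cos^{-d}\beta$ times Lebesgue measure. This follows from rotation invariance about $v_*$ and $|v'-v_*|=\cos\beta\,|v-v_*|$. For fixed $v$, the map $v_*\mapsto v'$ gives the factor $\sin^{-d}\beta$.

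Apply Cauchy–Schwarz in $v$ to the first and third terms, and in $v_*$ to the other two. The lemma follows with $\eta_p\lesssim\int b\,(\cos^{p-d/2}\beta+\sin^{p-d/2}\beta)\,d\sigma$, which tends to $0$. ∎

Let $\|\cdot\|_{k,p}$ be the $H^k_x$ norm with values in the space normed by $\|\cdot\|_p$. We always take $k\ge2n+2$. Let $\rho_F=\int F\,dv$.

**Lemma 3.2 (local theory).** *Let $F_0\in\mathcal S$ be nonnegative with positive density. There is a maximal solution $F\in C([t_0,T^*);\mathcal S)$ with $F\ge0$ and $\rho_F>0$. It is unique among $\mathcal S$-valued solutions, and it depends continuously on $F_0$ on compact subintervals. If $T^*<\infty$, then $\|F\|_{k,d+2}+\|1/\rho_F\|_\infty$ is unbounded.*

*Proof.* Suppose that
$$H\ge0,\qquad\|H\|_{k,d+2}+\|1/\rho_H\|_\infty\le A.\tag{3.1}$$
Then $\lambda[H]\ge4a\langle v\rangle-C$ with $a=a(A)>0$. By Sobolev embedding,
$$\|[\nabla_x^k,\lambda[H]]G\|_{0,p-1/2}\le CA\|G\|_{k-1,p+1/2},$$
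with $C$ independent of $p$. Norm $H^k_x$ by $\|\nabla^k\cdot\|^2+C_A\|\cdot\|^2$ with $C_A$ large. Interpolation then gives, for every $p$,
$$(\lambda[H]G,G)_{k,p}\ge2a\|G\|_{k,p+1/2}^2-C\|G\|_{k,p}^2.$$

Starting from $F^0=F_0$, solve $DF^{i+1}+\lambda[F^i]F^{i+1}=Q^+(F^i,F^i)$ with datum $F_0$. The iterates are nonnegative and lie in $\mathcal S$. Take $A$ to be twice the initial value in (3.1). While $F^i$ satisfies (3.1), Lemma 3.1 gives, for all $p\ge p(A)$,
$$\frac d{dt}\|F^{i+1}\|_{k,p}^2+2a\|F^{i+1}\|_{k,p+1/2}^2\le a\|F^i\|_{k,p+1/2}^2+C_p\big(\|F^i\|_{k,p}^2+\|F^{i+1}\|_{k,p}^2\big).\tag{3.2}$$

Used for one $p\ge d+4$, this bounds the iterates, and hence the time derivatives of $\|F^i\|^2_{k,d+2}$ and $\rho_{F^i}$. So (3.1) persists on an interval depending only on $A$ and $\|F_0\|_{k,p+1}$. Since (3.2) is linear, all higher weights are bounded on the same interval.

Derivatives in $x$ and $v$ distribute over $Q^+$ and $\lambda[\cdot]$ by the Leibniz rule. Each derivative therefore satisfies (3.2) in the norms $\|\cdot\|_{0,p}$, with a source controlled by earlier derivatives. Here we induct first on the order in $v$ and then on the order in $x$.

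Differences of successive iterates satisfy the same inequality without a source. So does the difference between $F$ and any other $\mathcal S$-valued solution, using the coercivity of $\lambda[F]$. This gives convergence and uniqueness, and continuous dependence follows by interpolation. Finally, (3.2) for $F$ itself bounds $\|F\|_{k,p}$ for as long as (3.1) holds, which is the continuation criterion. ∎

We now call the velocity variable $\xi$. Let $\mu=(2\pi)^{-d/2}e^{-|\xi|^2/2}$ and $\mathcal Lg=Q(\mu,g)+Q(g,\mu)$. All functions from here on are invariant under $O(d-n)$ acting on the last $d-n$ velocity components. By uniqueness, (1.1) preserves this symmetry.

The collision invariants with this symmetry have the following basis, orthonormal in $L^2(\mu)$:
$$\phi_0=\frac{|\xi|^2}{\sqrt{d(d+2)}},\qquad\phi_i=\xi_i\ \ (1\le i\le n),\qquad\phi_{n+1}=\frac{d+2-|\xi|^2}{\sqrt{2(d+2)}}.$$
Put $E=\phi\mu$ and $Pg=E\cdot\int g\phi\,d\xi$. Call $g$ *microscopic* if $Pg=0$. The function $Q(f,g)+Q(g,f)$ is always microscopic. We use the classical coercivity estimate, valid in every dimension [M2]:
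$$-\int\mathcal Lg\;g\,\mu^{-1}\,d\xi\gtrsim\int(g-Pg)^2\langle\xi\rangle\mu^{-1}\,d\xi.\tag{3.3}$$

Since $\lambda[\mu]\gtrsim\langle\xi\rangle$, Lemma 3.1 lets us fix $q\ge d+5$, and then $a,R_0>0$, such that
$$\int\mathcal Lg\;g\,\langle\xi\rangle^{2q}\,d\xi\le-a\|g\|_{q+1/2}^2+C\|g\|_{L^2(|\xi|\le R_0)}^2.\tag{3.4}$$
For small $\varepsilon>0$ define
$$m=\frac1{\mu+\varepsilon^2\langle\xi\rangle^{-2q}},\qquad(f,g)=\int fg\,m\,d\xi,\qquad|g|_0^2=(g,g),\qquad|g|_\pm^2=(\langle\xi\rangle^{\pm1}g,g).$$
We have $\langle\xi\rangle^{2q}\lesssim m\le\mu^{-1}$. So these norms control the moments of order at most three, and $P$ is bounded in them, uniformly in $\varepsilon$.

**Lemma 3.3.** *Uniformly for small $\varepsilon$:*

- *(a) $\big|(g,E)-\int g\phi\,d\xi\big|\lesssim\varepsilon|g|_-$.*
- *(b) $|Q(f,g)|_-\lesssim|f|_0|g|_++|f|_+|g|_0$.*
- *(c) $-(\mathcal Lh,h)\gtrsim|h|_+^2$ for microscopic $h$. Moreover $\mathcal L$ is an isomorphism between the microscopic subspaces for $|\cdot|_+$ and $|\cdot|_-$.*

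*Proof.* Part (a) follows from $1-\mu m=\varepsilon^2\langle\xi\rangle^{-2q}m$ and Cauchy–Schwarz.

For the rest, split $g=g_1+g_2$ with $g_1=\mu mg$. Then
$$mg=\frac{g_1}\mu=\frac{\langle\xi\rangle^{2q}g_2}{\varepsilon^2},\qquad|g|_0^2=\int\frac{g_1^2}\mu+\frac{\|g_2\|_q^2}{\varepsilon^2},$$
and similarly for $|\cdot|_\pm$.

Estimate (b) holds with $\mu^{-1}$ in place of $m$, by Cauchy–Schwarz and $\mu\mu_*=\mu'\mu_*'$. This handles $Q(f_1,g_1)$. Each remaining term contains $f_2$ or $g_2$. For these use $m\le\varepsilon^{-2}\langle\xi\rangle^{2q}$ and Lemma 3.1.

For (c), write
$$(\mathcal Lh,h)=\int\mathcal Lh_1\,h_1\,\mu^{-1}+\varepsilon^{-2}\int\mathcal Lh_2\,h_2\,\langle\xi\rangle^{2q}.$$
We have $Ph_1=-Ph_2=O(\varepsilon|h|_0)$, and $|h_2|\lesssim\varepsilon^2|h|$ pointwise on $|\xi|\le R_0$. So (3.3) and (3.4) give the coercivity, up to an error $O(\varepsilon^2|h|_0^2)$ that is absorbed.

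Given a microscopic $S$, Lax–Milgram yields a microscopic $h$ such that $m(\mathcal Lh-S)$ is a combination of the $\phi_i$. Since $\mathcal Lh-S$ is microscopic, it vanishes. ∎

## 4. The background and the linearized Euler equations

Assume $d\alpha_+>1$, and fix a profile from Theorem 2 with
$$\kappa:=d\alpha-1>0.$$

### 4.1. A length scale

There is a smooth $\psi(R)>0$, constant near $0$, with $\psi/R$ a positive analytic function of $R^{-r}$ near infinity, such that for some $a_0>0$
$$\min(Z',Z/R)-|\Sigma'|-Z\frac{\psi'}\psi-\Sigma\frac{|\psi'|}\psi\ge a_0\psi^{-r}.\tag{4.1}$$

To see this, choose $R_1>R_s$ so that the last inequality in Theorem 2 holds on $[0,R_1]$. Let $\chi$ increase smoothly from $0$ on $[0,R_s]$ to $1$ on $[R_1,\infty)$. Set $\psi'/\psi=\chi\,(R^{-1}-bR^{-1-r})$ with $b$ large.

For $R\le R_1$, the last two terms in (4.1) add up to $(Z-\Sigma)|\psi'|/\psi\ge0$. For $R\ge R_1$, the left side is at least $b(Z-\Sigma)R^{-1-r}-CR^{-r}$ with $C$ independent of $b$, and $Z-\Sigma\gtrsim R$ there. This proves (4.1).

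We place the blow-up at time $0$. For $t<0$ and $x\in\mathbb R^n$ put
$$\ell=(r|t|)^{1/r},\qquad y=x/\ell,\qquad\tau=-\log\ell,\qquad\varsigma=\sqrt{(d+2)/d},$$
$$u=\ell^{-\alpha}U(|y|)\frac y{|y|},\qquad c=\ell^{-\alpha}\frac{\Sigma(|y|)}\varsigma,\qquad L=\ell\,\psi(|y|),\qquad\Omega=L^{-r}.$$
Note that $d\tau=\ell^{-r}dt$. By (1.2), the density $c^d$, velocity $u$ and temperature $c^2$ solve the Euler equations associated with (1.1).

These functions are homogeneous under $(t,x)\mapsto(\lambda^rt,\lambda x)$, and they are smooth on $\{t\le0\}\setminus\{(0,0)\}$. Hence
$$L\approx\ell+|x|,\quad c\approx L^{-\alpha},\quad|\partial_t^i\nabla^j(u,c)|\lesssim L^{-\alpha-ri-j},\quad|\partial_t^i\nabla^jL|\lesssim L^{1-ri-j}.\tag{4.2}$$
Inequality (4.1) becomes
$$\lambda_{\min}(\nabla u)-\varsigma|\nabla c|-(\partial_t+u\cdot\nabla)\log L-\varsigma c|\nabla\log L|\ge a_0\Omega.\tag{4.3}$$

On the torus we take $\ell\le1$. We keep $(u,c,L)$ on $|x|\le2$ and use a fixed cutoff to make it equal to $(0,1,1)$ on $|x|\ge3$. Then (4.2) still holds.

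Set $\xi=(v-u)/c$, viewing $u$ as a vector in $\mathbb R^d$. The functions $\mu,\phi,E$ are evaluated at $\xi$, and velocity norms are taken in $\xi$. **All derivatives in $t$ and $x$ are taken at fixed $v$.** They commute with $D$. They also preserve microscopic functions, since these are the functions orthogonal to $1,v,|v|^2$.

### 4.2. Damping of high derivatives

For $W(t,x)\in\mathbb R^{n+2}$, the linearized Euler operator is
$$\mathcal EW:=\int\phi\,D(E\cdot W)\,d\xi=\partial_tW+(u_l+cA^l)\partial_lW+BW.$$
Repeated indices are summed from $1$ to $n$. Here $B=\int\phi\otimes DE\,d\xi$ satisfies $L^j|\nabla^jB|\lesssim\Omega$. The constant symmetric matrices $A^l=\int\xi_l\,\phi\otimes\phi\,\mu\,d\xi$ satisfy
$$Y\cdot A^lY'=\varsigma(Y_0Y_l'+Y_lY_0').$$

Let $w_j=L^j|\nabla^jW|$, and let $\varpi=L^{-n-2\theta}$ with $0\le\theta\le\kappa$. With $V=\nabla^{j-1}W$, define
$$\mathcal J_j=\int\Big\{\partial_iV\cdot\partial_i(u_l+cA^l)\,\partial_lV-\partial_iV\cdot\big[\partial_t\log L+(u_l+cA^l)\partial_l\log L\big]\partial_iV\Big\}L^{2j}\varpi\,dx.$$

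The term containing $\nabla c$ is $\varsigma\,\partial_ic\,(\partial_iV_0\,\partial_lV_l+\partial_iV_l\,\partial_lV_0)$. Two integrations by parts turn the first product into the second, with error $O(\int\Omega w_jw_{j-1}\varpi)$. After this the term is bounded pointwise by $\varsigma|\nabla c||\nabla V|^2$. So on $\mathbb R^n$, (4.3) gives
$$\mathcal J_j\ge\int\Omega\,(a_0w_j^2-C_jw_jw_{j-1})\,\varpi\,dx.\tag{4.4}$$
On the torus, (4.4) holds with the additional error $-C\int_{|x|\ge2}w_j^2$.

### 4.3. Finitely many unstable modes

Fix $\sigma=3\kappa/4$. Define Hilbert spaces of functions of $y\in\mathbb R^n$ by
$$\|W\|_X^2=\sum_{j\le k-1}\int|\psi^j\nabla^jW|^2\psi^{-n-2\sigma}dy,\qquad\|W\|_{X_0}^2=\sum_{j\le k-2}\int|\psi^j\nabla^jW|^2\psi^{-n-2\sigma-r}dy.$$
The space $C_c^\infty$ is dense in $X$, and the embedding $X\subset X_0$ is compact.

In the variables $(\tau,y)$ we have $\ell^r\mathcal E=\partial_\tau-\mathcal A$, with $\mathcal A$ independent of $\tau$. This is a symmetric hyperbolic system whose coefficients grow at most linearly. The usual energy estimates show that it generates a strongly continuous semigroup on $X$ and on $X_0$.

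For a compactly supported smooth solution of $\mathcal EW=0$, differentiation and integration by parts give
$$\frac d{dt}\int w_j^2\varpi\le-2j\mathcal J_j+\int\Omega\Big(Cw_j^2+C_j\sum_{i<j}w_i^2\Big)\varpi,$$
with $C$ independent of $j$. Use the weight $L^{-n-2\sigma}$ and sum over $j\le k-1$. For $k$ large, (4.4) absorbs the top-order term. Since $\|W\|_X^2=\ell^{2\sigma}\sum_j\int w_j^2L^{-n-2\sigma}dx$, we obtain
$$\frac d{d\tau}\|W\|_X^2\le-2\sigma\|W\|_X^2+C\|W\|_{X_0}^2.$$
Thus $\|e^{\tau\mathcal A}W\|_X\le e^{-\sigma\tau}\|W\|_X+C_\tau\|W\|_{X_0}$. By compactness of the embedding, the essential norm of $e^{\tau\mathcal A}$ on $X$ is at most $e^{-\sigma\tau}$.

So for every $\theta<\sigma$ the semigroup generated by $\mathcal A+\theta$ is quasi-compact. By [EN, Theorem V.3.1], the spectrum of $\mathcal A+\theta$ in $\{\operatorname{Re}\ge0\}$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup decays exponentially on the complementary spectral subspace.

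Fix $\theta$ with
$$\max(\kappa/2,\ \sigma-r/2)<\theta<\sigma\tag{4.5}$$
such that none of these eigenvalues lies on the imaginary axis. This excludes only countably many values. Let $\Pi$ be the finite-rank spectral projection, and $X_u$ its range. Then for some $a_1>0$ and all $\tau\ge0$,
$$\|e^{\tau(\mathcal A+\theta)}(1-\Pi)\|+\|e^{-\tau(\mathcal A+\theta)}\Pi\|\lesssim e^{-a_1\tau}.\tag{4.6}$$
By density there is a linear map $J:X_u\to C_c^\infty$ with $\Pi J=\mathrm{Id}$.

The parameters are chosen in the following order: the profile, $\psi$ and $q$; then $k$; then $\theta$; then a large amplitude $K$; finally the initial time $t_0<0$. Implicit constants below do not depend on $K$ or $t_0$.

## 5. The kinetic energy estimate

Define the collision rate and the local Knudsen number by
$$\nu=Kc^{d+1},\qquad\varepsilon=\Omega/\nu\approx K^{-1}L^\kappa.$$
Because $\kappa>0$, $\varepsilon$ is uniformly small for large $K$. This is where the dimensional hypothesis enters. We use the norms of Lemma 3.3 with this $\varepsilon(t,x)$, and we put
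$$\Lambda=\log(1/\varepsilon),\qquad\bar\varepsilon=\varepsilon+\mathbf 1_{|x|\ge2}.$$
Since $\mu m\langle\xi\rangle^2\lesssim\Lambda$, estimate (4.2) gives
$$|D\log m|\lesssim\Omega\langle\xi\rangle\min(\langle\xi\rangle^2,\Lambda),\qquad|\nabla\log m|\lesssim\Lambda/L.\tag{5.1}$$

The operator $KQ$ in the variable $v$ equals $\nu Q$ in the variable $\xi$. So the Leibniz rule applies to $\nu Q(\cdot,\cdot)$, with no derivative falling on $\nu$.

### 5.1. Decomposition

Let $g$ be the microscopic solution of $\nu\mathcal Lg=(1-P)D\mu$. In the variable $v$, the operators $\nu\mathcal L$ form a smooth family of isomorphisms between fixed polynomially weighted spaces. So $g$ is smooth in $(t,x)$ with values in the space normed by $\|\cdot\|_{q+1/2}$. Differentiating its equation and using Lemma 3.3(b),(c) inductively, we get
$$L^{ri+j}|\partial_t^i\nabla^jg|_+\lesssim\varepsilon.\tag{5.2}$$

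The Euler equations say that $PD\mu=0$ for $|x|\le2$. Hence $S:=-Dg-PD\mu$ satisfies $L^j|\nabla^jS|_-\lesssim\Omega\bar\varepsilon$.

Write an $\mathcal S$-valued solution of (1.1) as
$$F=K(\mu+g+f),\qquad f=E\cdot W+h,\qquad Ph=0.$$
Then
$$Df=\nu\mathcal Lh+\nu Q(f+g,f+g)+S.\tag{5.3}$$
Put $h_j=L^j|\nabla^jh|_+$. Taking moments in (5.3) gives
$$\mathcal EW=\mathcal R:=\int\phi\,(S-c\,\xi_l\partial_lh)\,d\xi,\qquad L^j|\nabla^j\mathcal R|\lesssim\Omega\Big(\bar\varepsilon+\sum_{i\le j+1}h_i\Big).\tag{5.4}$$

Let $G_j=E\cdot\nabla^jW+\nabla^jh$. Its second term is microscopic, so $|G_j|_0\approx|\nabla^jW|+|\nabla^jh|_0$. With a small constant $b>0$, chosen below independently of $K$, define
$$\mathcal N^2=\sum_{j\le k}b^j\int L^{2j}|G_j|_0^2\,\varpi\,dx,\qquad\mathcal D^2=\sum_{j\le k}\int(\nu h_j^2+\Omega w_j^2)\,\varpi\,dx,$$
$$\mathcal W^2=\sum_{j<k}\int\Omega w_j^2\,\varpi\,dx,\qquad I=\int\Omega\bar\varepsilon^2\varpi\,dx.$$
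We have $I\gtrsim1$. Since $\theta<\kappa$, $I$ is integrable in time up to $t=0$.

**Proposition 5.1.** *Let $k$ and then $K$ be large, and put $\delta=K^{-3/4}$. There are constants $a,C>0$, independent of $K$, such that whenever $\mathcal N\le2\delta$,*
$$\frac d{dt}\mathcal N^2+a\mathcal D^2\le C(\mathcal W^2+I).$$

### 5.2. Proof of Proposition 5.1

Call a term *negligible* if, for each $\eta>0$ and all sufficiently large $K$, it is bounded by $\eta\mathcal D^2+C_\eta(\mathcal W^2+I)$. Since $\Omega=\varepsilon\nu$, the following are negligible:

- the integral of $\Omega\varpi$ times a product of two of the quantities $w_i,h_i,\bar\varepsilon$ with $i\le k$, except for $w_k^2$;
- $\int\Omega\varepsilon w_k^2\varpi$, $\ \int\Omega\Lambda h_i^2\varpi$ and $\int_{|x|\ge2}w_k^2$.

Because $D$ commutes with $\nabla$,
$$DG_j=\nabla^jDf-[\nabla^j,DE]\cdot W-[\nabla^j,E]\cdot DW.$$
Using $d\xi=c^{-d}dv$, we find $\frac d{dt}\int L^{2j}|G_j|_0^2\varpi=T_1+T_2+T_3$, where
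$$T_1=2\int L^{2j}(\nabla^jDf,G_j)\,\varpi\,dx,$$
$$T_2=-2\int L^{2j}\big([\nabla^j,DE]\cdot W+[\nabla^j,E]\cdot DW,\ G_j\big)\,\varpi\,dx,$$
$$T_3=\iint L^{2j}G_j^2\,m\,\varpi\ D\log(L^{2j}m\varpi c^{-d})\,d\xi\,dx.$$

**The linear part of $T_1$.** The contribution of $S$ is negligible.

The function $\nabla^j(\nu\mathcal Lh)$ is microscopic. It equals $\nu\mathcal L\nabla^jh$ plus terms in which at least one derivative falls on $\mu$. By Lemma 3.3(a),(b), its pairing with $L^{2j}E\cdot\nabla^jW$ is $O(\nu\varepsilon w_j\sum_{i\le j}h_i)$, whose integral is negligible. By Lemma 3.3(b),(c), its pairing with $L^{2j}\nabla^jh$ is at most
$$-a\nu h_j^2+C\nu\sum_{i<j}h_i^2.$$

**The nonlinear part of $T_1$.** Write $\tilde f=f+g$ and $\nu\mathcal Q_j=L^j\nabla^j(\nu Q(\tilde f,\tilde f))$. This function is microscopic, so its contribution is at most
$$C\int\nu|\mathcal Q_j|_-(h_j+\varepsilon w_j)\,\varpi\,dx.$$
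It is therefore negligible once we show that
$$\int\nu|\mathcal Q_j|_-^2\,\varpi\,dx\le o(1)\,(\mathcal D^2+I)\qquad\text{as }K\to\infty.\tag{5.5}$$

Cover the torus, with bounded overlap, by balls $O$ whose radius is a small multiple of $L/\Lambda$. By (4.2) and (5.1), on each ball the quantities $L$, $\varepsilon$, $c$, $\langle\xi\rangle$ and $m$ are comparable to their values at the centre, uniformly in $v$. Put
$$\|\tilde f\|_{O,\bullet}^2=\sum_{i\le k}\int_OL^{2i-n}|\nabla^i\tilde f|_\bullet^2\,dx,\qquad\bullet\in\{0,+\}.$$

In each term of $\mathcal Q_j$, one factor carries at most $k/2$ derivatives. Apply the Hilbert-valued Sobolev inequality on $O$ to that factor. With Lemma 3.3(b) this gives
$$\int_O|\mathcal Q_j|_-^2L^{-n}dx\lesssim\Lambda^n\|\tilde f\|_{O,0}^2\|\tilde f\|_{O,+}^2.$$
By the hypothesis and (5.2), $\|\tilde f\|_{O,0}\lesssim\delta L^\theta+\varepsilon$. Hence
$$\nu\Lambda^n\|\tilde f\|_{O,0}^2\lesssim\Omega\,\Lambda^n\big(K^{-1/2}L^{2\theta-\kappa}+\varepsilon\big)=o(\Omega).$$
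This is uniform, because $2\theta>\kappa$ and $\Lambda\lesssim\log K+|\log L|$. Multiplying by $L^{-2\theta}$ and summing over the balls proves (5.5).

**The term $T_2$.** By (5.4),
$$DW=(v_l-u_l-cA^l)\partial_lW-BW+\mathcal R.$$
At most $j-1$ derivatives fall on $DW$, so $T_2$ contains at most $j$ derivatives of $W$ and $h$. It is thus negligible for $j<k$.

For $j=k$ only the part quadratic in $\nabla^kW$ matters. With $V=\nabla^{k-1}W$, Lemma 3.3(a) shows that this part equals, up to a negligible error,
$$-2k\int\partial_iV\cdot\Big[\int\phi\;\partial_iE^{\mathsf T}(v_l-u_l-cA^l)\,d\xi\Big]\partial_lV\ L^{2k}\varpi\,dx.$$
By the definition of $A^l$, each entry of the row vector $E^{\mathsf T}(v_l-u_l-cA^l)$ is microscopic. So is its $x_i$-derivative. Hence the matrix in square brackets is exactly $\partial_i(u_l+cA^l)$. We obtain $-2k$ times the first part of $\mathcal J_k$.

**The term $T_3$.** By (5.1) it is negligible for $j<k$.

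For $j=k$, consider first the factor
$$D\log L^{2k}=2k\,(\partial_t+(u_l+c\xi_l)\partial_l)\log L.$$
By Lemma 3.3(a), it contributes $-2k$ times the second part of $\mathcal J_k$, up to negligible terms.

For the remaining factor $D\log(m\varpi c^{-d})$, use $G_k^2\le2(E\cdot\nabla^kW)^2+2(\nabla^kh)^2$. In (5.1), take the bound $\langle\xi\rangle^2$ for the first term and $\Lambda$ for the second. The contribution is at most $C_0\int\Omega w_k^2\varpi$ plus a negligible term. The constant $C_0$ is independent of $k$, of $K$ and of $\theta\in[0,\kappa]$.

**Conclusion.** Choose $k$ so that also $2ka_0\ge C_0+1$. By (4.4), up to negligible terms,
$$\frac d{dt}\int L^{2j}|G_j|_0^2\varpi\le\int\Big(-a\nu h_j^2+C\nu\sum_{i<j}h_i^2-\mathbf 1_{j=k}\,\Omega w_k^2\Big)\varpi.$$
Multiply by $b^j$ and sum, with $b$ small enough to absorb the terms $\nu h_i^2$ with $i<j$. Then take $\eta$ small and $K$ large. ∎

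## 6. Proof of Theorem 1

Choose $t_0<0$ so close to $0$ that $\int_{t_0}^0I\,dt\le K^{-2}$. Write $\ell_0$ and $\tau_0$ for the corresponding values of $\ell$ and $\tau$.

**Initial data.** For $z\in X_u$ with $\|z\|_X\le\delta$, put
$$W_z(x)=\ell_0^\theta\,(Jz)(x/\ell_0).$$
For $t_0$ close to $0$ this is supported in $|x|<1$. Let $M_z$ be the local Maxwellian with the same mass, momentum and energy densities as $\mu+E\cdot W_z$. It is smooth and positive, because $W_z$ is small.

Let $F$ be the solution from Lemma 3.2 with $F(t_0)=KM_z$. Then $W(t_0)=W_z$ and $f(t_0)=M_z-\mu-g$. We have
$$L^j|\nabla^j(M_z-\mu)|\lesssim\mu^{3/4}\sum_{i\le j}L^i|\nabla^iW_z|.$$
With (5.2) and $\theta<\kappa$, this gives
$$\mathcal N(t_0)\lesssim\|z\|_X+K^{-1}.\tag{6.1}$$

Define
$$\mathcal H_z(t)=\sup_{[t_0,t]}\mathcal N^2+\int_{t_0}^t\mathcal D^2\,dt',$$
and set $\mathcal H_z=\infty$ from the maximal existence time on.

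While $\mathcal N\le2\delta$, the Sobolev inequality on balls of radius comparable to $L$ gives
$$\|K^{-1}F(t,x,\cdot)-\mu\|_q\lesssim\delta L^\theta,\tag{6.2}$$
where the norm is taken in $\xi$. In particular $\rho_F=Kc^d(1+O(\delta))$. Also $\|F\|_{k,d+2}$ is bounded on compact subintervals of $[t_0,0)$. By Lemma 3.2, the solution cannot end at a negative time before $\mathcal H_z$ has exceeded $4\delta^2$.

**The fluid equation.** Let $\chi_0$ be a smooth cutoff, equal to $1$ on $|x|\le1$ and supported in $|x|<2$. As functions of $(\tau,y)$, set
$$\widetilde W=\ell^{-\theta}\chi_0W,\qquad\widetilde{\mathcal R}=\ell^{r-\theta}\mathcal E(\chi_0W).$$
Then
$$\partial_\tau\widetilde W=(\mathcal A+\theta)\widetilde W+\widetilde{\mathcal R},\qquad\widetilde W(\tau_0)=Jz.\tag{6.3}$$

A change of variables gives
$$\|\widetilde W\|_X^2\,d\tau=\sum_{j<k}\int|L^j\nabla^j(\chi_0W)|^2\,\psi^{r-2(\sigma-\theta)}\,\Omega\varpi\,dx\,dt,$$
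$$\|\widetilde{\mathcal R}\|_X^2\,d\tau=\sum_{j<k}\int|L^j\nabla^j\mathcal E(\chi_0W)|^2\,\psi^{-r-2(\sigma-\theta)}\,\Omega^{-1}\varpi\,dx\,dt.$$
Use (4.5) in the first identity. In the second use (5.4) and $\Omega\lesssim\nu/K$. Terms involving $W$ on $|x|\ge1$ are bounded by $C\mathcal N^2\lesssim I$. So while $\mathcal N\le2\delta$,
$$\mathcal W^2dt\lesssim\|\widetilde W\|_X^2\,d\tau+I\,dt,\qquad\|\widetilde{\mathcal R}\|_X^2\,d\tau\lesssim(K^{-1}\mathcal D^2+I)\,dt.\tag{6.4}$$

**Choice of $z$.** Let $\gamma:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,\delta^2]$ and to $0$ on $[2\delta^2,\infty]$. Put $\mathcal F_z=\gamma(\mathcal H_z)\widetilde{\mathcal R}$, extended by zero to all $\tau\ge\tau_0$. By (6.4),
$$\|\mathcal F_z\|_{L^2_\tau X}\lesssim K^{-1/2}\delta+K^{-1}\lesssim K^{-1}.\tag{6.5}$$
Define
$$\Psi(z)=-\int_{\tau_0}^\infty e^{-(\tau-\tau_0)(\mathcal A+\theta)}\,\Pi\mathcal F_z(\tau)\,d\tau.$$

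For each $\tau$, the function $\mathcal F_z(\tau)$ is continuous in $z$. This follows from Lemma 3.2, since the cutoff vanishes strictly before a solution can end. On bounded $\tau$-intervals $\mathcal F_z$ is uniformly bounded, because the moments of $\nabla^jh$ in (5.4) are controlled by $\mathcal N$. The tails of the integral are uniformly small by (4.6) and (6.5). Thus $\Psi$ is continuous.

Moreover $\|\Psi(z)\|_X\le CK^{-1}\le\delta$. Brouwer's theorem gives a point $z=\Psi(z)$, and it satisfies $\|z\|_X\lesssim K^{-1}$.

**Closing the estimate.** Take this $z$. By (6.1), $\mathcal H_z(t_0)<\delta^2$. Let $[t_0,t_1]$ be any interval on which $\mathcal H_z\le\delta^2$. There $\mathcal F_z=\widetilde{\mathcal R}$, so (6.3) and $z=\Psi(z)$ give
$$\Pi\widetilde W(\tau)=-\int_\tau^\infty e^{-(\tau'-\tau)(\mathcal A+\theta)}\,\Pi\mathcal F_z(\tau')\,d\tau'.$$
For $(1-\Pi)\widetilde W$ use the forward Duhamel formula.

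By (4.6), (6.5) and Young's inequality, $\|\widetilde W\|_{L^2_\tau X}\lesssim K^{-1}$ on this interval. Then (6.4) gives $\int_{t_0}^{t_1}\mathcal W^2dt\lesssim K^{-2}$. Proposition 5.1 and (6.1) now yield, for large $K$,
$$\mathcal H_z(t_1)\le CK^{-2}\le\tfrac12K^{-3/2}=\tfrac12\delta^2.$$
By continuity, the solution exists on all of $[t_0,0)$ and satisfies (6.2) there.

At $x=0$ we have $u=0$ and $c=\ell^{-\alpha}\Sigma(0)/\varsigma$. So (6.2) gives
$$\int F(t,0,v)\,dv=Kc^d\,(1+O(\ell^\theta)),\qquad\int|v|^2F(t,0,v)\,dv=dKc^{d+2}\,(1+O(\ell^\theta)).$$
Since $\ell=(r|t|)^{1/r}$, these are the stated rates. Away from $x=0$ the functions $u$ and $c$ are bounded, and by (6.2) so are both densities. Translating time by $T=|t_0|$ completes the proof. ∎
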